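\documentclass{amsart}

\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{enumerate}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{example}[equation]{Example}
\newtheorem{rem}[equation]{Remark}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Xt}{\tilde{\mathcal{X}}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\m}{\mathfrak{m}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\length}{length}
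\DeclareMathOperator{\disc}{disc}

\begin{document}

\title{Explicit resolution of $X_0(N)$ at the primes $2$ and $3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
If $p$ is $2$ or $3$ and $p^2$ divides $N$, then the Katz--Mazur model of the modular curve $X_0(N)$ can have wild quotient singularities in characteristic $p$. We resolve these singularities explicitly. Together with work of Deligne--Rapoport and Edixhoven, this determines the minimal regular model over $\ZZ$ of every curve $X_0(N)$ of positive genus. As applications, we give a closed formula for the component group of $J_0(N)$ at any prime whose square divides $N$, and we extend to the primes $2$ and $3$ Edixhoven's theorem that this group is Eisenstein.
\end{abstract}

\maketitle

\section{Introduction}\label{Sintro}

The \emph{Katz--Mazur model} of the modular curve $X_0(N)$ is the normalization of the $j$-line $\PP^1_{\ZZ}$ in the function field of $X_0(N)$. Away from the cusps, it is the coarse moduli scheme of elliptic curves with a cyclic subgroup of order $N$. It is smooth over $\ZZ[1/N]$. At a prime $p$ dividing $N$ the moduli problem is still regular (\cite{KM}), but the coarse scheme can have quotient singularities at points with extra automorphisms. One has to resolve them in order to find the minimal regular model of $X_0(N)$, and from it the group $\Phi$ of components of the N\'eron model of the Jacobian $J_0(N)$ at $p$.

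If $p^2 \nmid N$, then the model is semistable at $p$, and its singularities were determined by Deligne and Rapoport (\cite[VI.6.9]{DR}). If $p \geq 5$, then the singularities are tame and cyclic, and Edixhoven resolved them in 1990 (\cite{Ed90}). Dolce and Mercuri (\cite{DM}) use his work to write down the intersection matrices of the minimal regular model for $N$ prime to $6$. As they point out in their introduction, the lack of a suitable regular model at $2$ and $3$ is what forces this restriction on $N$.

This paper treats the remaining case, in which $p \leq 3$ and $p^2 \mid N$. Here the automorphism group of the supersingular elliptic curve, taken modulo $\pm 1$, is $A_4$ or $S_3$, so the singularities can be wild. Cohomological information about them has been obtained in some cases without resolving them, see \cite{CNS}. The closest wild singularities whose resolution is known are the quotients of $k[[x,y]]$ by $\ZZ/2$ studied by Artin (\cite{Ar}), the $\ZZ/p$-quotients of products of curves studied by Lorenzini (\cite{Lo18}), and the weak wild arithmetic quotient singularities of Obus and Wewers (\cite{OW}). In all of these works the group acts on a power series ring over a discrete valuation ring. The rings that occur for $X_0(N)$ are not of this form, since they have mixed characteristic and reducible special fiber.

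Our knowledge of $\Phi$ has followed that of the regular model. For $p \geq 5$, the group was computed for squarefree $N$ by Mazur and Rapoport (\cite[Appendix]{Ma}), and further cases were studied by Edixhoven (\cite{Ed91}) and, in prime power level, by Lorenzini (\cite{Lo95}) and Ling (\cite{Ling}). We know of no earlier formula that covers all levels divisible by $p^2$, even for $p \geq 5$. The group $\Phi$ is called \emph{Eisenstein} if the Hecke operator $T_\ell$ acts on it as $\ell+1$ for every prime $\ell \nmid N$. This property was established by Ribet (\cite{Ri}) in the semistable setting, and by Edixhoven (\cite{Ed91}) for all $N$ when $p \geq 5$.

\subsection{Results and techniques}\label{Sresults}
Write $N = p^nM$ with $p \nmid M$ and $n \geq 2$. For $p \leq 3$, we describe the minimal resolution of the Katz--Mazur model, including all multiplicities and intersection numbers (Theorem \ref{Tresolution}). The only levels left out are $4$ and $8$, for which the curve has genus zero. We then list the curves that must be contracted to reach the minimal regular model (Theorem \ref{Tminimal}); there are none if $M \geq 5$. For every prime $p$, we determine the structure of the group $\Phi$ (Theorem \ref{Tcomponent}), and we show that $\Phi$ is Eisenstein for $p \leq 3$ as well (Theorem \ref{Thecke}).

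Only five resolution graphs occur at wild points, however large $n$ is. For instance, let $p=2$. If $M>1$, then every wild point has the graph $D_4$. If $N = 2^n \geq 16$, there is a single singular point, and its graph has six vertices, with one node if $n$ is even and two nodes if $n$ is odd. In this case we find
$$\Phi \cong \bigoplus_{j=3}^{n} \ZZ/4^{\lfloor (j-3)/2\rfloor}.$$

The proof avoids computing rings of invariants. The complete local ring of the moduli problem at a supersingular point has two parameters, one for the source of the isogeny and one for its target. Modulo $p$, the automorphisms act on each parameter by fractional linear transformations. (This form of a weakly ramified action is also used in \cite[\S4]{OW}.) Since $p$ vanishes to high order at the point, certain monomials in the equations of the components of the special fiber are then very nearly invariant. After at most three blow-ups, each of them can be made exactly invariant, locally, by multiplying it by a unit. This produces enough invariants to show that the quotient of the blown-up surface has only toric singularities, and these are resolved by continued fractions. The same invariants locate the strict transforms of the original components.

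\subsection{Outline}\label{Soutline}
In \S\ref{Squotients}, we give criteria for a quotient of a regular surface to be regular or toric, which hold for groups of any order. In \S\ref{Smodel}, we recall the Katz--Mazur model and make the group actions explicit for $p \leq 3$. The singularities are resolved in \S\ref{Sresolution}, and the minimal regular model is found in \S\ref{Sminimal}. The applications to component groups are in \S\ref{Scomponent}. They depend on a computation of elementary divisors, which is carried out in the appendix.

\subsection{Notation}\label{Snotation}
We fix a prime $p$ and a level $N = p^nM$ with $p \nmid M$ and $n \geq 2$, and we write $n = 2r+\delta$ with $\delta \in \{1,2\}$. Let $k = \overline{\FF}_p$, let $W$ be its ring of Witt vectors, and let $K = \Frac W$. We denote by $\X$ the Katz--Mazur model over $W$, and by $\Xt$ its minimal resolution. Nothing is lost by working over $W$, since the formation of the minimal regular model commutes with this base change (\cite[Proposition 9.3.28]{Liu}).

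Let $\psi$ be the index of $\Gamma_0(M)$ in $\mathrm{SL}_2(\ZZ)$, let $\varepsilon_h$ be the number of elliptic points of order $h \in \{2,3\}$ of $\Gamma_0(M)$, and put $\nu = (p-1)\psi/12$. A \emph{$(-b)$-curve} is a smooth rational curve of self-intersection $-b$. On a normal surface we use Mumford's rational intersection numbers. Thus the pullback of a divisor to a resolution is its strict transform plus the unique exceptional $\QQ$-divisor that makes the sum orthogonal to all exceptional curves.

\section{Quotients of regular surfaces}\label{Squotients}

In this section all rings are $W$-algebras, and $G$ is a group of finite order $h$ acting faithfully by $W$-automorphisms. We allow $p$ to divide $h$.

\begin{lem}\label{Llength}
Let $A$ be a normal domain of dimension two such that $A^G$ is noetherian and $A$ is finite over $A^G$. Let $f,g \in A^G$, and assume that every prime of $A$ containing $f$ and $g$ has height two and residue field $k$. If $0 < \length A/(f,g) \leq h$, then $f$ and $g$ generate a maximal ideal of $A^G$.
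\end{lem}

\begin{proof}
Localize at a maximal ideal of $A^G$ containing $f$ and $g$. By normality, $A^G$ and $A$ are Cohen--Macaulay modules over this local ring, of ranks $1$ and $h$. So the colength of $(f,g)$ in either one is its multiplicity, which is proportional to the rank (\cite[\S14, \S17]{Mat}). Summing over the maximal ideals gives $\length A/(f,g) = h \cdot \length A^G/(f,g)$.
\end{proof}

For the rest of the section, $A$ is a complete regular local ring of dimension two with residue field $k$, and $s,t$ is a regular system of parameters. The following is a special case of the lemma.

\begin{cor}\label{Cregular}
Suppose that $f \in s^eA^\times$ and $g \in A$ are invariant, and that $g$ has order $h/e$ on the curve $V(s)$. Then $A^G$ is regular with parameters $f,g$. The image of $V(s)$ is $V(f)$, and the ramification index along it is $e$.
\end{cor}

Assume now that $G$ preserves the ideals $(s)$ and $(t)$. We call $(i,j) \in \ZZ^2$ a \emph{$G$-exponent} if $s^it^jA^\times$ contains a $G$-invariant element. The $G$-exponents form a group.

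\begin{prop}\label{Ptoric}
Suppose that $(h,0)$ and $(-a,1)$ are $G$-exponents, where $0<a<h$. Let $h/a = b_1 - 1/(b_2 - \cdots - 1/b_l)$, with all $b_i \geq 2$.
\begin{enumerate}[(i)]
\item The exceptional fiber of the minimal resolution of $\Spec A^G$ consists of $(-b_i)$-curves $E_i$, $1 \leq i \leq l$. The strict transform of the image of $V(t)$, the curves $E_1,\ldots,E_l$, and the strict transform of the image of $V(s)$ form, in this order, a chain with normal crossings.
\item Let $C \subset \Spec A$ be a $G$-stable regular curve on which $G$ acts faithfully and $s$ is a uniformizer. Then the strict transform of the image of $C$ is regular, meets $E_1$ transversally, and meets no other $E_i$. If $C'$ is a second such curve, and $t$ has orders $w < w' \leq \infty$ on $C$ and $C'$, then the two strict transforms have intersection number $\lfloor w/h \rfloor$.
\end{enumerate}
\end{prop}

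\begin{proof}
Let $\Lambda \subset \ZZ^2$ be the lattice of index $h$ generated by $(h,0)$ and $(-a,1)$. Choose a homomorphism $\lambda \mapsto g_\lambda$ that assigns to each $\lambda \in \Lambda$ an invariant element with exponent $\lambda$. Take the coarsest subdivision of the positive quadrant that is regular for the dual lattice $\Lambda^\vee$. Its rays have primitive generators $v_0 = (0,1)$, $v_1 = (1/h,a/h), \ldots, v_{l+1}$, and $v_{i-1}+v_{i+1} = b_iv_i$. The subdivision defines a normal toric modification of $\Spec A$ (\cite[\S\S9--10]{Ka}). Its charts are the spectra of the rings $A_\tau = A[s^it^j : (i,j) \in \tau^\vee \cap \ZZ^2]$, where $\tau$ runs through the two-dimensional cones, and its exceptional curves are projective lines indexed by $v_1,\ldots,v_l$. The group $G$ acts on each $A_\tau$.

Fix $\tau$, and let $\lambda,\lambda'$ be the basis of $\Lambda$ that spans $\tau^\vee$. Each monomial of $A_\tau$ lies in $(g_\lambda,g_{\lambda'})$, except possibly for the $h$ monomials in the half-open parallelogram spanned by $\lambda$ and $\lambda'$. Multiplication by $s$ or $t$ strictly increases any linear form in the interior of $\tau$. Filtering by these $h$ monomials, ordered by such a form, we get $\length A_\tau/(g_\lambda,g_{\lambda'}) \leq h$.

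Next, suppose that the support $E$ of $V(g_\lambda)$ is exceptional. Write $\lambda' = u\lambda_0$, with $u>0$ and $\lambda_0$ primitive in $\ZZ^2$. Then $E$ is an affine line whose coordinate is the monomial with exponent $\lambda_0$, and $g_{\lambda'}$ restricts to a nonzero constant times the $u$th power of this coordinate. The order of $g_\lambda$ along $E$ is $|\det(\lambda,\lambda_0)| = h/u$. Hence $A_\tau/(g_\lambda,g_{\lambda'}-\alpha)$ has length $h$ for every $\alpha \in W$.

By Lemma \ref{Llength}, the quotient of the modification by $G$ is regular, its exceptional curves are smooth and rational, and the curves in (i) form a chain with normal crossings. The order of $g_\lambda$ along the $i$th member of the chain, $0 \leq i \leq l+1$, is $\langle v_i,\lambda\rangle$. Intersecting the divisor of $g_\lambda$ with $E_i$ gives $E_i^2 = -b_i$. This proves (i).

For (ii), use the chart belonging to $v_0$ and $v_1$. On its quotient, $S = g_{(h,0)}$ is an equation for $E_1$, and $T = g_{(-a,1)}$ is a coordinate on $E_1$. The restrictions of $S$ and $T$ to $C$ are invariant and have orders $h$ and $w-a$. So $w \equiv a \pmod h$ if $w$ is finite, and their orders on $C/G$ are $1$ and $\lfloor w/h \rfloor$. Therefore $C/G$ embeds in this chart, transversally to $E_1$. For finite $w$ it has a local equation $T = (\text{unit})\cdot S^{\lfloor w/h\rfloor}$. As $\lfloor w/h \rfloor < \lfloor w'/h \rfloor$, the last assertion follows.
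\end{proof}

\begin{rem}\label{Rcorrection}
We will need two chains: a single $(-b)$-curve, when $h/a = b$, and a chain of $b-1$ curves of self-intersection $-2$, when $h/a = b/(b-1)$. Suppose that the image of $V(s)$ is part of a proper curve. Inverting the intersection matrix of the chain shows that passing to the strict transform lowers the self-intersection of this curve by $1/b$ in the first case, and by $(b-1)/b$ in the second.
\end{rem}

\section{The Katz--Mazur model}\label{Smodel}

\subsection{The special fiber}\label{Sfiber}
Here $p$ is arbitrary. Put $\DD = \{-n,-n+2,\ldots,n\}$, and for $d \in \DD$ let $m_d = \varphi(p^{(n-|d|)/2})$, where $\varphi$ is Euler's function. If $n$ is odd, we set $m_0 = 0$. Then
$$\sum_{d>0} m_d = p^r, \qquad \mu := \sum_{d \in \DD} m_d = 2p^r+m_0.$$
For an integer $d$, let $f_d = y-x^{p^d}$ if $d \geq 0$, and $f_d = x-y^{p^{-d}}$ if $d<0$. We use the following facts from \cite[Theorems 6.6.1, 13.4.6, 13.4.7 and \S8.2]{KM}. For the cusps, where the assertion is a computation with the Tate curve, see \cite[\S1.2]{Ed90}.

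\begin{enumerate}[(i)]
\item The special fiber of $\X$ is $F = \sum_{d \in \DD} m_dC_d$, where each $C_d$ has normalization $X_0(M)_k$. (The $(a,b)$-component of \cite{KM} is our $C_{a-b}$.) A supersingular point lies on all the $C_d$, and any other point lies on just one.
\item Let $z$ be a closed point of $F$ that is not a cusp, and let $H = H_z$ be its automorphism group modulo $\pm1$. Then $\hat{\OO}_{\X,z} = B^H$, where the deformation ring $B$ is regular and $H$ acts faithfully. If $z$ is ordinary, the reduced special fiber of $\Spec B$ is regular.
\item If $z$ is supersingular, then $B$ has regular parameters $x,y$, which are deformation parameters of the source and the target of the $p^n$-isogeny, and $p$ is a unit times $\prod_{d \in \DD} f_d^{m_d}$. The preimage of $C_d$ is $V(f_d)$. It is $H$-stable, and $H$ acts faithfully on it, because it is the deformation space in characteristic $p$ of the source or the target.
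\item The complete local ring at a cusp is $W[\zeta][[t]]$, with $\zeta$ a root of unity of $p$-power order.
\end{enumerate}

\begin{lem}\label{Lintersection}
For $d \neq d'$, the intersection number $C_d \cdot C_{d'}$ on $\X$ is $\nu p^{\min(|d|,|d'|)}$ if $dd'>0$, and $\nu$ otherwise. Moreover, $C_{\pm n}^2 = -\nu p^{n-1}$, and $C_d^2 = -p^{|d|}\psi/6$ for $|d|<n$.
\end{lem}

\begin{proof}
By the projection formula, a supersingular point $z$ contributes the length of $B/(f_d,f_{d'})$ divided by $|H_z|$. This length is $p^{\min(|d|,|d'|)}$ if $dd'>0$, and $1$ otherwise. The mass formula (\cite[Corollary 12.4.6]{KM}) gives $\sum_z 1/|H_z| = \nu$. Summing a geometric series, we find that $\sum_{d' \neq d} m_{d'}\, C_{d'}\cdot C_d$ is $\nu p^{n-1}$ if $|d|=n$, and $2\nu p^{(n+|d|)/2-1}$ otherwise. Now use $F \cdot C_d = 0$.
\end{proof}

\subsection{Automorphisms in characteristics $2$ and $3$}\label{Sauto}
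Assume that $p \leq 3$. Put $q=4$ if $p=2$, and $q=3$ if $p=3$. An ordinary elliptic curve over $k$ has no automorphisms other than $\pm1$, so $\X$ and the $C_d$ are regular away from the supersingular points. There is a single supersingular curve $\mathcal{E}$, and $\Gamma := \Aut(\mathcal{E})/\{\pm1\}$ has order $q(q-1)$.

\begin{lem}\label{Lmobius}
There is an elliptic curve over $\ZZ_p[[T]]$ whose closed fiber has Frobenius of square $-p$, and whose base change to $W[[T]]$ is a universal deformation of $\mathcal{E}$, such that $\Gamma$ acts on $k[[T]]$ as the group of all substitutions
$$T \mapsto \frac{T}{a+cT}, \qquad a \in \FF_q^\times,\ c \in \FF_q.$$
\end{lem}

\begin{proof}
Take the Hesse cubic $X^3+Y^3+Z^3 = TXYZ$ with origin $(1:-1:0)$ if $p=2$, and the Legendre curve $Y^2 = X(X-1)(X+1-T)$ if $p=3$. The closed fiber has $p+1$ points, so its Frobenius has square $-p$. In both cases, the usual formula for the $j$-invariant reduces modulo $p$ to
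$$1/j = (T^{-q}-T^{-1})^{q-1}.$$
So $j$ has order $|\Gamma|$ in $k[[T]]$. It has order at least $|\Gamma|$ in the universal deformation ring modulo $p$, on which $\Gamma$ acts faithfully. Hence our deformation is universal, and $\Gamma$ is the Galois group of $k((T))/k((j))$. The $q(q-1)$ substitutions in the statement all fix $j$.
\end{proof}

The only cyclic subgroup of order $p^n$ in $\mathcal{E}$ is the kernel of the $n$th power of Frobenius. So the supersingular points of $\X$ are the $\Gamma$-orbits of cyclic subgroups of order $M$, and $H_z$ is the stabilizer of a representative of the orbit $z$.

\begin{lem}\label{Lcount}
If $M=1$, there is one supersingular point $z$, and $H_z = \Gamma$. If $M>1$, then every $H_z$ has order at most $3$. For $h \in \{2,3\}$, the number of points with $|H_z| = h$ is then $\varepsilon_h/2$ if $h=p$, and $\varepsilon_h$ if $h \neq p$.
\end{lem}

\begin{proof}
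A subgroup of $\Gamma$ of order greater than $3$ either contains the four-group in $A_4$ or equals $S_3$. Its preimage in $\Aut(\mathcal{E})$ spans an order of $p$-power index in $\End(\mathcal{E})$. It therefore acts irreducibly on $\mathcal{E}[\rho]$ for every prime $\rho \neq p$, and cannot be a stabilizer if $M>1$.

The subgroups $H \subset \Gamma$ of order $h$ are all conjugate. The preimage of $H$ generates a ring $\OO$ isomorphic to $\ZZ[i]$ or $\ZZ[\zeta_3]$, and $\mathcal{E}[M]$ is free of rank one over $\OO/M$. So $H$ fixes $\varepsilon_h$ cyclic subgroups of order $M$, just as in characteristic zero. The number of orbits with stabilizer of order $h$ is $\varepsilon_h$ divided by the index of $H$ in its normalizer. This index is $2$ if $h=p$, and $1$ otherwise.
\end{proof}

In \S\ref{Sfiber}(iii), we view the $n$th power of Frobenius as an endomorphism of $\mathcal{E}$, and we take for $x$ and $y$ the parameter $T$ of Lemma \ref{Lmobius} on its source and its target. An element $\gamma \in H$ acts on the source as $\gamma$, and on the target as the $n$th Frobenius twist of $\gamma$. Identifying elements of $\FF_q$ with their Teichm\"uller lifts, we obtain
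\begin{equation}\label{Eaction}
\gamma(x) \equiv \frac{x}{a+cx}, \qquad \gamma(y) \equiv \frac{y}{a'+c'y} \pmod{pB},
\end{equation}
where $a' = a^{p^n}$ and $c' = c^{p^n}$.

\begin{defn}\label{Dwild}
A supersingular point $z$ is \emph{wild} if $p$ divides $|H_z|$. A wild point is \emph{twisted} if $N = 2^n$ with $n$ odd, and \emph{diagonal} otherwise.
\end{defn}

If $|H| = p$, we choose the representative of the orbit so that $H$ is generated by the element with $a=c=1$. At a diagonal point we then have $(a',c') = (a,c)$ for all $\gamma \in H$. So $\gamma$ equals its Frobenius twist in $\Gamma$, and it acts on $x$ and on $y$ by the same power series over $W$. It follows that the ideal $(f_0) = (y-x)$ is $H$-stable at every diagonal point, even if $n$ is odd.

\section{Resolution of the singularities}\label{Sresolution}

In this section we assume that $p \leq 3$ and $N \neq 4,8$. Until \S\ref{Smain}, we fix a wild point, with deformation ring $(B,\m)$ and group $H$. Write $H = P \rtimes Z$, where $P$ consists of the elements with $a=1$ and $Z$ of those with $c=0$, and let $Q = |P|$. Either $Q=p$ and $Z$ is trivial, or $Q=q$ and $Z \cong \FF_q^\times$. Our assumptions on $N$ give
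\begin{equation}\label{Edeep}
p \in \m^\mu \quad \text{and} \quad \mu \geq Q+1 \geq 3.
\end{equation}
Put $\xi = f_{-n}$ and $\eta = f_n$. These elements generate $H$-stable ideals, and they are congruent to $x$ and $y$ modulo $\m^4$.

\subsection{Almost invariant functions}\label{Salmost}

\begin{defn}
An element $g \in \Frac(B)^\times$ is \emph{almost invariant} if $\sigma(g)/g \in 1+\m^Q$ for all $\sigma \in P$.
\end{defn}

The almost invariant elements form a group under multiplication.

\begin{lem}\label{Lalmost}
The element $\xi^Q$ is almost invariant. So is $g := f_0/(\xi\eta)$ at a diagonal point, and so are $g_+ := f_1/(\xi^2\eta)$ and $g_- := f_{-1}/(\xi\eta^2)$ at a twisted point.
\end{lem}

\begin{proof}
Let $\sigma \in P$. Let $d$ be a nonnegative element of $\DD$, or let $d=0$ if the point is diagonal. Then $c' = c^{p^d}$, and \eqref{Eaction} gives
$$\sigma(f_d) \equiv f_d\,(1+c'y)^{-1}(1+cx)^{-p^d} \pmod{pB}.$$
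The ideal $(f_d)$ is stable, so the difference of the two sides lies in $f_dB \cap \m^\mu = f_d\,\m^{\mu-1}$. By \eqref{Edeep},
$$\sigma(f_d)/f_d \equiv (1+c'y)^{-1}(1+cx)^{-p^d} \pmod{\m^Q}.$$
The same holds for $f_{-d}$ with $cx$ and $c'y$ interchanged. Since $p \in \m^Q$, the $Q$th and the $p^n$th power of an element of $1+\m$ lie in $1+\m^Q$. In particular, $\sigma(\xi)/\xi \equiv (1+cx)^{-1}$ and $\sigma(\eta)/\eta \equiv (1+c'y)^{-1}$ modulo $\m^Q$. All the assertions follow.
\end{proof}

The next lemma is the classical averaging argument for Hilbert's Theorem 90, with an estimate for the denominator.

\begin{lem}\label{Lcorrect}
Let $\Y \to \Spec B$ be a nonempty sequence of $H$-equivariant blow-ups of closed points, and let $A$ be the complete local ring of $\Y$ at a closed point fixed by $P$. If $f$ is almost invariant, then $f\cdot(1+\m A)$ contains a $P$-invariant element.
\end{lem}

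\begin{proof}
The ideal $\m A$ is generated by $x$ or by $y$, say by $x$. By \eqref{Eaction} and \eqref{Edeep}, each $\sigma \neq 1$ in $P$ satisfies $x-\sigma(x) \equiv cx^2 \pmod{\m^3}$ with $c \neq 0$. Hence
$$\theta := \frac{x^{Q-1}}{\prod_{\sigma \neq 1}(x-\sigma(x))} \in x^{1-Q}A^\times.$$
By Lagrange interpolation, $\sum_{\sigma \in P}\sigma(\theta) = 1$. So the $P$-invariant element
$$\sum_{\sigma \in P}\sigma(\theta f) = f\cdot\Big(1+\sum_{\sigma \in P}\sigma(\theta)\Big(\frac{\sigma(f)}{f}-1\Big)\Big)$$
lies in $f\cdot(1+xA)$.
\end{proof}

\begin{rem}\label{Rtame}
Suppose that $H$ fixes the point, and preserves the ideals generated by the two regular parameters $s,t$ of $A$. Suppose also that $\gamma(t)/t$ has residue $1$ for all $\gamma \in Z$. Then a $P$-exponent $(i,j)$ is an $H$-exponent whenever $|Z|$ divides $i$, as one sees by taking the trace under $Z$ of the corresponding $P$-invariant element. This remark applies to all the pairs $s,t$ used below. Indeed, by \eqref{Eaction}, the residue of $\gamma(f_d)/f_d$ is $1/a'$ for $d \geq 0$ and $1/a$ for $d<0$, where $a'=a$ at a diagonal point and $a'=a^2$ at a twisted point.
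\end{rem}

\subsection{Diagonal points}\label{Sdiagonal}
Let $\Y$ be the blow-up of the closed point of $\Spec B$, with exceptional curve $D$. Since $H$ acts on $\m/\m^2$ by scalars, it fixes $D$ pointwise. The strict transforms of $V(\eta)$, $V(\xi)$ and $V(f_0)$ meet $D$ in three distinct points $z_+$, $z_-$ and $z_0$.

\begin{prop}\label{Pdiagonal}
The quotient $\Y/H$ is singular exactly at the images of $z_+$, $z_-$ and $z_0$. At each of these three points Proposition \ref{Ptoric} applies with $V(s) = D$, and the value of $h/a$ is as follows:
$$\begin{array}{c|cc}
 & z_\pm & z_0 \\ \hline
|H| = p & p/(p-1) & p \\
H = \Gamma & q & q/(q-1)
\end{array}$$
On the minimal resolution of $\Y/H$, the strict transform of the image of $D$ is a $(-2)$-curve.
\end{prop}

\begin{proof}
At any other closed point of $D$, the function $1/g$ is a local equation for $D$. By Lemmas \ref{Lalmost} and \ref{Lcorrect}, there is a $P$-invariant local equation, and we take its norm under $Z$. Next take any function that restricts to a uniformizer of $D$, form its norm under $P$, and then the trace of the result under $Z$. This gives an invariant of order $Q$ on $D$. By Corollary \ref{Cregular}, the quotient and the image of $D$ are regular here, and the ramification index along $D$ is $|Z|$.

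At $z_+$, let $s = \xi$ and $t = \eta/\xi$. The functions $\xi^Q$ and $1/g$ show that $(Q,0)$ and $(1,1)$ are $P$-exponents, and hence so is $(1-Q,1)$. By Remark \ref{Rtame}, we may take $a = Q-1$ in Proposition \ref{Ptoric}, both for $h=p$ and for $h = q(q-1)$. The point $z_-$ is symmetric to $z_+$.

At $z_0$, let $s = \xi$ and $t = f_0/\xi$. Now $(Q,0)$ and $(-1,1)$ are $P$-exponents. If $h=p$, we take $a=1$. If $h = q(q-1)$, we take $a = (q-1)^2$, which is divisible by $q-1$ and congruent to $1$ modulo $q$. This proves the table.

By the projection formula, the image of $D$ has self-intersection $-|Z|^2/|H|$. Remark \ref{Rcorrection} shows that its strict transform has self-intersection
$$-\frac1p - 2\cdot\frac{p-1}{p} - \frac1p = -2 \qquad\text{or}\qquad -\frac{q-1}{q} - 2\cdot\frac1q - \frac{q-1}{q} = -2$$
in the two cases.
\end{proof}

\subsection{Twisted points}\label{Stwisted}
Here $Q=4$ and $|H| = 12$. Blow up the closed point of $\Spec B$, and then the two points where the exceptional curve meets the strict transforms of $V(\eta)$ and $V(\xi)$. The resulting surface $\Y$ contains a $(-3)$-curve $D$ with coordinate $\eta/\xi$, and two $(-1)$-curves $D_+$ and $D_-$ with coordinates $\eta/\xi^2$ and $\xi/\eta^2$. The group $P$ fixes all three curves pointwise. The group $Z$ fixes $D_\pm$ pointwise, and multiplies the coordinate of $D$ by a character of order $3$. Let $z_\pm$ and $z'_\pm$ be the points of $D_\pm$ with coordinates $0$ and $1$. They lie on the strict transforms of $V(f_{\pm n})$ and $V(f_{\pm1})$, respectively.

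\begin{prop}\label{Ptwisted}
The quotient $\Y/H$ is singular exactly at the images of $z_\pm$ and $z'_\pm$. At each of these four points Proposition \ref{Ptoric} applies with $V(s) = D_\pm$ and $h/a = 2$. On the minimal resolution of $\Y/H$, the strict transforms of the images of $D_-$, $D$, $D_+$ form a chain of smooth rational curves with normal crossings and self-intersections $-4$, $-1$, $-4$.
\end{prop}

\begin{proof}
By symmetry it is enough to look at $D$ and $D_+$. We use Lemma \ref{Lcorrect} throughout, noting that the correcting factor restricts to $1$ on the exceptional curves.

A closed point of $D$ outside $D_\pm$ has stabilizer $P$. There, $1/g_+$ is a unit times $\xi^2$, and $g_-/g_+$ restricts to $(\xi/\eta)^2$ on $D$. As $p=2$, the latter function has order $2$ on $D$ after we subtract a constant. So Corollary \ref{Cregular} applies with $e=2$.

At a closed point of $D_+$ other than $z_+$, $z'_+$ and $D \cap D_+$, the function $1/g_+$ is again a unit times $\xi^2$, and $g_+^2\xi^4 = (f_1/\eta)^2$ restricts to $(1-\xi^2/\eta)^2$ on $D_+$. Correct both functions, take the norm of the first and the trace of the second under $Z$, and subtract a constant from the second. Then Corollary \ref{Cregular} applies to $H$ with $e=6$.

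At $D \cap D_+$, let $s = \eta/\xi$ and $t = \xi^2/\eta$, so that $\xi = st$ and $\eta = s^2t$. Both $f_1/\eta$ and $f_{-1}/\xi$ are units. So $1/g_+$ and $1/g_-$ give the $P$-exponents $(2,2)$ and $(4,2)$. By Remark \ref{Rtame}, $(6,0)$ and $(0,2)$ are $H$-exponents. Corollary \ref{Cregular} shows that the quotient is regular, and that the images of $D$ and $D_+$ cross normally.

At $z_+$, let $s = \xi$ and $t = \eta/\xi^2$. At $z'_+$, let $s = \xi$ and $t = f_1/\xi^2$. At both points $(4,0)$ is a $P$-exponent. So is $(2,1)$ at $z_+$, coming from $1/g_+$, and so is $(-2,1)$ at $z'_+$, coming from $g_+$. In either case $(12,0)$ and $(-6,1)$ are $H$-exponents, and $h/a=2$.

Finally, the image of $D$ has self-intersection $2^2\cdot(-3)/12 = -1$, and the image of $D_+$ has self-intersection $6^2\cdot(-1)/12 = -3$. Resolving the two singular points on the latter lowers this number by $1/2+1/2$.
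\end{proof}

\subsection{The minimal resolution}\label{Smain}
We can now describe $\Xt$. We keep the name $C_d$ for the strict transform of $C_d$.

\begin{thm}\label{Tresolution}
Let $p \leq 3$ and $N \neq 4,8$. The singular points of $\X$ are the supersingular points $z$ with $h := |H_z| > 1$, which are counted in Lemma \ref{Lcount}. The fiber of $\Xt \to \X$ above such a point is a tree of smooth rational curves with normal crossings, as follows (see Figure \ref{Fgraphs}).
\begin{enumerate}[(a)]
\item Suppose that $p \nmid h$. If $p^n \equiv 1 \pmod h$, it is a single $(-h)$-curve $E_+ = E_- = E_0$ of multiplicity $\mu/h$. Otherwise it consists of two $(-2)$-curves $E_+$ and $E_-$ of multiplicity $p^r$.
\item Suppose that $h=p$. It consists of a central $(-2)$-curve of multiplicity $\mu$ and three arms. Two of the arms are chains of $p-1$ curves of self-intersection $-2$, ending in $E_+$ and $E_-$. On these, the $i$th curve from the center has multiplicity $\mu-i(\mu-p^r)/p$. The third arm is a $(-p)$-curve $E_0$ of multiplicity $(\mu+m_0)/p$.
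\item Suppose that $N = 3^n$, or that $N = 2^n$ with $n$ even. It consists of a central $(-2)$-curve of multiplicity $\mu' := \mu/(q-1)$ and three arms. Two of the arms are $(-q)$-curves $E_+$ and $E_-$ of multiplicity $(\mu'+p^r)/q$. The third is a chain of $q-1$ curves of self-intersection $-2$, ending in $E_0$. On it, the $i$th curve from the center has multiplicity $\mu'-i(\mu'-m_0)/q$.
\item Suppose that $N = 2^n$ with $n$ odd. It consists of two intersecting $(-3)$-curves, two $(-2)$-curves $E_+,E'_+$ meeting the first, and two $(-2)$-curves $E_-,E'_-$ meeting the second. All six have multiplicity $2^{r-1}$.
\end{enumerate}
Each $C_d \subset \Xt$ is isomorphic to $X_0(M)_k$ and meets this fiber once, transversally. It does so on $E_+$, $E_0$ or $E_-$ according as $d>0$, $d=0$ or $d<0$, except that $C_{\pm1}$ meets $E'_\pm$ in case (d). For $d \neq d'$, the intersection number of $C_d$ and $C_{d'}$ above $z$ is
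$$\Big\lfloor \frac{p^{\min(|d|,|d'|)}-1}{h} \Big\rfloor \ \text{ if } dd'>0, \qquad 0 \ \text{ otherwise.}$$
\end{thm}

\begin{figure}
\begin{center}
\setlength{\unitlength}{1mm}
\begin{picture}(124,38)(0,-7)
\put(3,22){\circle*{2}}\put(14,22){\circle*{2}}\put(21,22){\circle*{2}}
\put(28,22){\circle*{2}}\put(39,22){\circle*{2}}\put(21,13){\circle*{2}}
\put(14,22){\line(1,0){14}}\put(21,22){\line(0,-1){9}}
\put(8.5,22){\makebox(0,0){$\cdots$}}\put(33.5,22){\makebox(0,0){$\cdots$}}
\put(1,25){$E_-$}\put(37,25){$E_+$}\put(23,12){$E_0$}\put(14,12){$-p$}
\put(18.5,-5){(b)}

\put(55,22){\circle*{2}}\put(64,22){\circle*{2}}\put(73,22){\circle*{2}}
\put(64,15){\circle*{2}}\put(64,4){\circle*{2}}
\put(55,22){\line(1,0){18}}\put(64,22){\line(0,-1){7}}
\put(64,10.5){\makebox(0,0){$\vdots$}}
\put(53,25){$E_-$}\put(71,25){$E_+$}\put(66,3){$E_0$}
\put(52,17){$-q$}\put(70,17){$-q$}
\put(61.5,-5){(c)}

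\put(98,15){\circle*{2}}\put(108,15){\circle*{2}}
\put(91,22){\circle*{2}}\put(91,8){\circle*{2}}
\put(115,22){\circle*{2}}\put(115,8){\circle*{2}}
\put(98,15){\line(1,0){10}}
\put(98,15){\line(-1,1){7}}\put(98,15){\line(-1,-1){7}}
\put(108,15){\line(1,1){7}}\put(108,15){\line(1,-1){7}}
\put(89,25){$E_-$}\put(113,25){$E_+$}\put(89,2.5){$E'_-$}\put(113,2.5){$E'_+$}
\put(96.5,10){$-3$}\put(104,10){$-3$}
\put(100.5,-5){(d)}
\end{picture}
\end{center}
\caption{The resolution graphs of the wild points. A vertex without a number is a $(-2)$-curve. The horizontal arms in (b) have $p-1$ vertices each, and the vertical arm in (c) has $q-1$ vertices.}\label{Fgraphs}
\end{figure}

\begin{proof}
Case (a) is tame, and the computation is the one made in \cite{Ed90} for $p \geq 5$. Here $H$ acts on $\xi$ and $\eta$ modulo $\m^2$ by a faithful character and its $p^n$th power. Taking traces shows that Proposition \ref{Ptoric} applies to $B$, with $s = \xi$, $t = \eta$ and $a \equiv p^n \pmod h$. For $0 \leq d<n$, the order of $\eta$ on $V(f_d)$ is $p^d$, and $\lfloor p^d/h\rfloor = \lfloor (p^d-1)/h \rfloor$. Together with the symmetric statement, this gives the intersection numbers for $dd' \geq 0$. If there is only one exceptional curve, then $p^{|d|}>h$ for $d \neq 0$. So $C_d$ meets it at the same point as $C_{\pm n}$ for $\pm d>0$, and these two points are distinct. Thus $C_d$ and $C_{d'}$ are disjoint above $z$ if $dd'<0$.

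The graphs in (b) and (c) are given by Proposition \ref{Pdiagonal}. For $0<d<n$, the strict transform of $V(f_d)$ on $\Y$ passes through $z_+$, and $t = \eta/\xi$ has order $p^d-1$ on it. So the assertions about the $C_d$ follow from Proposition \ref{Ptoric}.

The graph in (d) arises from Proposition \ref{Ptwisted} by contracting the $(-1)$-curve, which meets no $C_d$. For $3 \leq d<n$, the strict transform of $V(f_d)$ passes through $z_+$, and $t = \eta/\xi^2$ has order $2^d-2$ on it. We conclude as before, because $\lfloor (2^d-2)/12 \rfloor = \lfloor (2^d-1)/12 \rfloor$.

None of the fibers contains a $(-1)$-curve, so the resolution is minimal. The multiplicities are the unique solution of the linear equations saying that the special fiber is orthogonal to each exceptional curve. The listed values satisfy these equations, since $\sum_{d>0}m_d = p^r$.
\end{proof}

\begin{rem}
The theorem determines the whole intersection matrix of $\Xt$. Indeed, the number of regular supersingular points is $\nu-\sum 1/|H_z|$, where $z$ runs through the singular points, and at each of them the $C_d$ have the equations $f_d=0$.
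\end{rem}

\section{The minimal regular model}\label{Sminimal}

The levels of genus zero that are divisible by $4$ or $9$ are $4$, $8$, $9$, $12$, $16$ and $18$. In these cases $\PP^1_\ZZ$ is a smooth model, and we exclude them.

\begin{thm}\label{Tminimal}
Let $p \leq 3$, and assume that $X_0(N)$ has positive genus. The minimal regular model of $X_0(N)$ over $W$ is obtained from $\Xt$ by contracting the following curves, in the order given.
\begin{enumerate}[(i)]
\item If $M \in \{3,4\}$ and $n$ is even, the curve $C_0$.
\item If $M=2$ and $n$ is even, the curves $C_0$ and $E_0$.
\item If $M=1$ and $n$ is even, the curve $C_0$, the curves of the third arm starting from $E_0$, and the central curve. If $p=2$, also $C_2$ and $C_{-2}$.
\item If $M=1$ and $n$ is odd, the curves $C_1$ and $C_{-1}$. If $p=2$, also $E'_+$ and $E'_-$.
\end{enumerate}
In all other cases, $\Xt$ is the minimal regular model.
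\end{thm}

\begin{proof}
The self-intersection of $C_d$ on $\Xt$ is at most the number in Lemma \ref{Lintersection}, and it is strictly smaller if $\X$ is singular. That number is at most $-\psi/6$. If $M>5$, then $\psi>6$. If $M=5$, then $\psi=6$ and $\X$ is singular, as $\varepsilon_2=2$. So $\Xt$ has no $(-1)$-curves for $M \geq 5$. For $M = 1,2,3,4$ we have $\psi = 1,3,4,6$, and Lemma \ref{Lintersection} shows that every $C_d$ not named in the theorem has self-intersection at most $-2$. It remains to check that the named curves can be contracted in turn, and that no further $(-1)$-curves appear. Recall that a smooth rational component is a $(-1)$-curve if it meets the rest of the fiber just once, transversally, in a component of the same multiplicity.

If $M=4$, then $p=3$, the model $\X$ is regular, and $C_0^2=-1$. The other components have self-intersection at most $-3$, and contracting $C_0$ raises this by $1$. If $M=3$ or $M=2$, there is one supersingular point, and $C_0$ meets only $E_0$, which has multiplicity $m_0$. For $M=3$, contracting $C_0$ turns $E_0$ into a $(-2)$-curve. For $M=2$, it turns $E_0$ into a $(-1)$-curve. In this case $n \geq 4$, so the remaining components have self-intersection less than $-4$, and contracting $E_0$ raises this by $1$.

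Let $M=1$ and let $n$ be even. Then $\mu'=m_0$. So $C_0$, the third arm and the central curve form a chain of constant multiplicity, which can be contracted starting from $C_0$. Afterwards $E_\pm^2 = 1-q$, and we are done if $p=3$. If $p=2$, then $C_{\pm2}$ meets only $E_\pm$, and both have multiplicity $2^{r-1}$. Contracting $C_{\pm 2}$ leaves $E_\pm^2=-2$.

Let $M=1$ and let $n$ be odd. If $p=3$, then $C_{\pm1}$ meets only $E_\pm$, and both have multiplicity $2\cdot3^{r-1}$. Contracting $C_{\pm1}$ leaves $E_\pm^2=-2$. If $p=2$, then $C_{\pm1}$ meets only $E'_\pm$, and both have multiplicity $2^{r-1}$. Contracting $C_{\pm1}$ and then $E'_\pm$ turns the two $(-3)$-curves into $(-2)$-curves.
\end{proof}

\begin{example}
For the levels of genus one, Theorems \ref{Tresolution} and \ref{Tminimal} give the Kodaira types $\mathrm{IV}^*$, $\mathrm{I}_1^*$, $\mathrm{I}_3^*$, $\mathrm{IV}$ at $p=2$ for $N = 20,24,32,36$, and $\mathrm{IV}^*$, $\mathrm{III}$ at $p=3$ for $N = 27,36$. These are the known reduction types of the corresponding elliptic curves. The levels $20$, $27$ and $32$ are instances of cases (b), (c) and (d) of Theorem \ref{Tresolution}.
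\end{example}

\section{Component groups}\label{Scomponent}

\subsection{The structure of the group}\label{Sstructure}
Now $p$ is arbitrary again. For a lattice $\Lambda$ with a nondegenerate integral symmetric form, let $\disc \Lambda = \Lambda^\vee/\Lambda$. Let $L$ be the group of vertical divisors on $\Xt$ modulo the special fiber. By Raynaud's theorem (\cite[Theorem 9.6.1]{BLR}), the group of geometric components of the N\'eron model of $J_0(N)$ at $p$ is
$$\Phi = \disc L.$$
The image in $\Phi$ of a divisor of degree zero on $X_0(N)_K$ is obtained by extending the divisor to $\Xt$ and intersecting it with the vertical divisors.

Let $R = \bigoplus_z R_z \subset L$, where $R_z$ is spanned by the exceptional curves above the singular point $z$. Then $L_0 := L/R$ is the group of vertical Weil divisors on $\X$ modulo $F$. It has rank $n$, and carries the rational form of Lemma \ref{Lintersection}. Intersecting the strict transform of a divisor on $\X$ with the exceptional curves defines its \emph{class} in $\disc R$. Let $L_1 \subset L_0$ be the kernel of the class map. Pullback identifies $L_1$ isometrically with the orthogonal complement of $R$ in $L$.

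\begin{defn}\label{Dinvariants}
For $3 \leq j \leq n$, put $e_j = 2\lfloor (j-1)/2 \rfloor$ if $p=2$. If $p$ is odd, put
$$e_j = \begin{cases}
j-2 & \text{if } n-j \text{ is odd or } j \equiv 2 \pmod p,\\
j & \text{if } n-j \text{ is even and positive, and } p \mid j,\\
j-1 & \text{otherwise.}
\end{cases}$$
Define rational numbers by $a_j = p^{e_j}(p+1)\psi/12$ for $j \geq 3$, and
$$(a_1,a_2) = \begin{cases}
\big((p-1)\psi/12,\ (p+1)\psi/12\big) & \text{if } n \text{ is odd or } p=2,\\
\big(\psi/6,\ (p^2-1)\psi/24\big) & \text{otherwise.}
\end{cases}$$
For $h \in \{2,3\}$, let $s_h = \varepsilon_h/2$ if $h=p$, and $s_h = \varepsilon_h$ otherwise. Put $K_2 = \QQ(\sqrt{-1})$ and $K_3 = \QQ(\sqrt{-3})$. Let $I_h = \emptyset$ if $s_h=0$, and otherwise let
$$I_h = \begin{cases}
\{1\} & \text{if } p \text{ is inert in } K_h,\\
\{1,\ldots,n\}\setminus\{\delta\} & \text{if } p \text{ is split in } K_h,\\
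\{1,2\} & \text{if } p \text{ is ramified in } K_h.
\end{cases}$$
Finally, let $b_j = a_j\prod_{h:\, j \in I_h} h^2$ and $\Psi_h = (\ZZ/h)^{|I_h|}$.
\end{defn}

For a divisor $\sum_d x_dC_d$ we write $x^\pm = \sum_{\pm d>0}x_d$, and we set $x_0=0$ if $n$ is odd.

\begin{lem}\label{Lclasses}
Assume that $M>1$ or $p \geq 5$. There is an orthogonal decomposition $\disc R \cong \Psi_2^{s_2}\oplus\Psi_3^{s_3}$ in which the image of $L_0$ is the diagonally embedded group $\Psi_2\oplus\Psi_3$. If $s_h>0$, then the kernel of $L_0 \to \Psi_h$ is defined by the following congruences modulo $h$:
\begin{equation}\label{Econgruences}
\begin{cases}
x^-+p^nx^++x_0 \equiv 0 & \text{if } p \text{ is inert in } K_h,\\
x_d \equiv 0 \text{ for all } |d|<n & \text{if } p \text{ is split in } K_h,\\
x^++x_0 \equiv x^-+x_0 \equiv 0 & \text{if } p \text{ is ramified in } K_h.
\end{cases}
\end{equation}
\end{lem}

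\begin{proof}
Each singular point has $|H_z| = h \in \{2,3\}$. The points and their resolutions are given by Theorem \ref{Tresolution} for $p \leq 3$, and by \cite{Ed90} for $p \geq 5$ (see also \cite[\S3.1]{DM}).

In the inert case there are $s_h$ singular points, each resolved as in Theorem \ref{Tresolution}(a). In the split case, each $C_d$ with $|d|<n$ contains $s_h$ singular points that lie on no other component, and each is resolved by one $(-h)$-curve meeting $C_d$ transversally. We sort these points into $s_h$ sets containing one point of each such $C_d$. In both cases the assertion is read off from the graphs.

In the ramified case there are $s_p$ points, each resolved as in Theorem \ref{Tresolution}(b). Let $u_+,u_-,u_0,u \in \disc R_z$ be the classes of the dual basis vectors for $E_+,E_-,E_0$ and the central curve. The relations along the arms express all other generators in terms of these, and give $u = pu_+ = pu_- = pu_0$. The relation at the center is $2u = (p-1)(u_++u_-)+u_0$. So $u_0 = u_++u_-$ and $u=0$, and $\disc R_z$ is $(\ZZ/p)^2$ with basis $u_+,u_-$.
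\end{proof}

\begin{thm}\label{Tcomponent}
Let $p$ be any prime, and let $N = p^nM$ with $p \nmid M$ and $n \geq 2$.
\begin{enumerate}[(i)]
\item If $M>1$ or $p \geq 5$, then the $b_j$ are integers, and
$$\Phi\oplus\Psi_2^2\oplus\Psi_3^2 \;\cong\; \Psi_2^{s_2}\oplus\Psi_3^{s_3}\oplus\bigoplus_{j=1}^n \ZZ/b_j.$$
This determines $\Phi$, since finite abelian groups can be cancelled from direct sums.
\item If $M=1$ and $p \leq 3$, then $\Phi \cong \bigoplus_{j=3}^n \ZZ/a_j$.
\end{enumerate}
\end{thm}

\begin{proof}
Part (i): We use the standard description of an overlattice by an isotropic subgroup. The group $\Omega = \disc L_1 \oplus \disc R$ has a perfect pairing with values in $\QQ/\ZZ$. Its subgroup $G = L/(L_1\oplus R)$ is isotropic, and $\Phi = G^\perp/G$. Let $\Psi \subset \disc R$ be the sum of one of the copies of $\Psi_2$ and one of the copies of $\Psi_3$ (omitting $\Psi_h=0$ if $s_h=0$). Since $G \cong L_0/L_1$, Lemma \ref{Lclasses} shows that the orthogonal projection $\Omega \to \Psi$ restricts to an isomorphism on $G$. This has two consequences. First, $G$ is a direct summand of $G^\perp$, so $G^\perp \cong \Phi\oplus\Psi$. Second, the pairing between $G$ and $\Psi$ is perfect, so $\Omega = G^\perp\oplus\Psi$. Hence $\Omega \cong \Phi\oplus\Psi^2$. By Proposition \ref{PL1}, $\disc L_1 \cong \bigoplus_j \ZZ/b_j$.

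Part (ii): If $N$ is $4$ or $8$, then both sides vanish. Otherwise, the graphs in Theorem \ref{Tresolution}(c) and (d) give $|\disc R| = q^2(q-1) = 1/(a_1a_2)$. By Proposition \ref{PL0},
$$|\Phi| = |\disc R|\cdot|\det L_0| = a_3\cdots a_n,$$
which is a power of $p$. So we may work over $\ZZ_p$. Write $L_0\otimes\ZZ_p = U \perp U'$ as in Lemma \ref{Lsplit}. The preimage of $U$ in $L\otimes\ZZ_p$ has determinant $|\disc R|\,a_1a_2 = 1$ up to a unit, so it is a unimodular orthogonal summand. Its complement maps isometrically onto $U'$. Hence $\Phi \cong \disc U'$.
\end{proof}

\begin{example}
At $p=2$ we get $\ZZ/2\oplus\ZZ/6$ for $N=28$, the group $\ZZ/3\oplus\ZZ/6$ for $N=40$, and $(\ZZ/4)^2\oplus\ZZ/16$ for $N=128$. At $p=3$ we get $\ZZ/9$ for $N=81$, and $\ZZ/3\oplus(\ZZ/9)^2$ for $N=243$. For $N=p^2$ with $p \geq 5$, we recover the known cyclic group of order $(p^2-1)/24$.
\end{example}

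\subsection{The Hecke action}\label{Shecke}
Let $D$ be a Weil divisor on $\X$, and let $z$ be a closed point of $F$. Since $\X$ has quotient singularities, some positive multiple $iD$ is the divisor of a function $f$ near $z$. For a $\ZZ$-valued valuation $v$ of the function field centered at $z$, put $v(D) = v(f)/i$. We say that $D$ is \emph{integral at $z$} if $v(D) \in \ZZ$ for all such $v$. This holds if and only if the pullback of $D$ to $\Xt$ has integer coefficients above $z$. So it always holds if $z$ is regular, and otherwise it means that the class of $D$ in $\disc R_z$ vanishes.

Consider a finite morphism between two such models. The pullback of a divisor that is integral at $z$ is integral at every point above $z$. The pushforward of a divisor that is integral at every point above $z$ is integral at $z$, by the formula for the valuation of a norm.

\begin{thm}\label{Thecke}
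Let $p \leq 3$. For every prime $\ell \nmid N$, the Hecke operator $T_\ell$ acts on $\Phi$ as multiplication by $\ell+1$.
\end{thm}

\begin{proof}
We may assume that $N \neq 4,8$. Let $\X'$ be the Katz--Mazur model of $X_0(N\ell)$, and let $\pi_1,\pi_2\colon \X' \to \X$ be the degeneracy maps. They are finite of degree $\ell+1$, and both pull $C_d$ back to the component of $\X'$ with the same index. So $T_\ell = \pi_{2*}\pi_1^*$ and its transpose act on vertical divisors as $\ell+1$. Let $D$ be the closure in $\X$ of a divisor of degree zero on $X_0(N)_K$, and put $D' = (T_\ell-\ell-1)D$. By the projection formula, $D'\cdot C_d=0$ for all $d$. We will show that $D'$ is integral everywhere. Its pullback to $\Xt$ is then a divisor with integer coefficients and with degree zero on every component, so its image in $\Phi$ vanishes. Every element of $\Phi$ is the image of some $D$, so this will prove the theorem.

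We first claim that $\pi_1(z') = \pi_2(z')$ if $z' \in \X'$ is singular. Such a point is given by cyclic subgroups $G_M$ and $G_\ell$ of $\mathcal{E}$, of orders $M$ and $\ell$, that are stable under an automorphism $\alpha \neq \pm1$. The ring $\ZZ[\alpha]$ is a principal ideal domain, so $G_\ell$ is the kernel of an element of $\ZZ[\alpha]$. This element maps $G_M$ onto itself, which proves the claim.

Now let $z \in \X$ be singular. The discriminant group of a tree is generated by the dual basis vectors of all its terminal vertices but one. Indeed, if we move towards the omitted vertex, the relation at each vertex expresses the next generator in terms of earlier ones. So by Theorem \ref{Tresolution}, the classes of the $C_d$ generate $\disc R_z$, and there is a vertical divisor $V$ such that $D-V$ is integral at $z$. By the claim, a point $z'$ with $\pi_2(z')=z$ is either regular or satisfies $\pi_1(z')=z$. In both cases $\pi_1^*(D-V)$ is integral at $z'$. Hence $T_\ell(D-V)$ is integral at $z$, and so is $D' = (T_\ell-\ell-1)(D-V)$.
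\end{proof}

\appendix

\section{Elementary divisors of the intersection form}\label{Sappendix}

Let $\rho$ be a prime. We say that a $\ZZ_\rho$-lattice with a $\QQ_\rho$-valued symmetric form has \emph{type} $(c_1,c_2,\ldots)$ if its Gram matrix can be brought into diagonal form with these entries by row and column operations that are invertible over $\ZZ_\rho$. We compute the types of the lattices $L_0$ and $L_1$ of \S\ref{Sstructure}. The only inputs are Lemmas \ref{Lintersection} and \ref{Lclasses}.

For $V = \sum_d x_dC_d$, put
\begin{gather*}
\phi_i^\pm = p^i\sum_{\pm d \geq \delta+2i}x_d \quad (0 \leq i \leq r), \qquad
y_i^\pm = \phi_i^\pm-\phi_{i-1}^\pm \quad (1 \leq i \leq r),\\
\alpha = x^+-x^-, \qquad \beta = x_0-\tfrac{p-1}{2}(x^++x^-), \qquad \kappa = p^{\delta-1}(p+1)\psi/12.
\end{gather*}
We use $x_0$ and $\beta$ as coordinates only if $n$ is even. Note that $\phi_0^\pm = x^\pm$, and that the $\phi_i^\pm/p^i$ and $x_0$ are integral coordinates on the group of vertical divisors. For $V=F$, every $\phi_i^\pm$ equals $p^r$. It follows that $\alpha$, $\beta$ and the $y_i^\pm$ are linear forms on $L_0$.

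\begin{lem}\label{Lform}
We have
$$-V\cdot V = \kappa\sum_{i=1}^r\big((y_i^+)^2+(y_i^-)^2\big)+
\begin{cases}
\nu\alpha^2 & \text{if } n \text{ is odd},\\[2pt]
\frac{(p^2-1)\psi}{24}\,\alpha^2+\frac{\psi}{6}\,\beta^2 & \text{if } n \text{ is even.}
\end{cases}$$
\end{lem}

\begin{proof}
The divisor $F$ lies in the radical of both sides, so it is enough to compare the bilinear forms on pairs $C_d,C_{d'}$ with $d \neq d'$. If $dd' \leq 0$, the sum over $i$ contributes $0$, and the last term contributes $-\nu$. If $0<d=\delta+2i<d'$, the last term contributes $\nu p^{\delta-1}$, and the sum contributes
$$\kappa\Big(\sum_{l=1}^{i}(p^l-p^{l-1})^2-p^i(p^{i+1}-p^i)\Big) = -\nu p^d-\nu p^{\delta-1}.$$
The case of two negative indices is symmetric. These values agree with Lemma \ref{Lintersection}.
\end{proof}

We will use two elementary rules. First, if all entries of a Gram matrix are divisible by $c$, and some of the basis vectors have Gram matrix $c$ times an invertible matrix, then these vectors span an orthogonal summand. The complement is the lattice with the remaining coordinates, and its form is found by completing the square in the eliminated coordinates. Second, eliminating $\phi$ from $(u-\phi)^2/\omega+(\phi-v)^2$ in this way leaves $(u-v)^2/(\omega+1)$.

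\begin{prop}\label{PL0}
For every prime $\rho$, the lattice $L_0\otimes\ZZ_\rho$ has type $(a_1,\ldots,a_n)$.
\end{prop}

\begin{proof}
\emph{The case $\rho \neq p$.} The forms $\alpha$, $\beta$ and $y_i^\pm$ are coordinates on $L_0\otimes\ZZ_\rho$, and Lemma \ref{Lform} is a diagonalization. We number the coordinates so that $\alpha$ has index $\delta$ and, for even $n$, the form $\beta$ has index $1$. Up to powers of $p$, the coefficients are then $a_1,\ldots,a_n$.

\emph{The case $\rho = p \neq 2$.} The involution $C_d \mapsto C_{-d}$ splits the lattice into two orthogonal eigenspaces. On the symmetric part, $\beta$ and the $y_i^+/p^{i-1}$ are coordinates, as one sees by subtracting a multiple of $F$ to make $\phi_r^\pm=0$. The form is diagonal, with coefficients $\psi/6$ (for even $n$) and $2\kappa p^{2i-2}$ for $1 \leq i \leq r$. Up to units, these are the $a_j$ with $n-j$ odd.

The antisymmetric part has the coordinates $\phi_i := \phi_i^+ \in p^i\ZZ_p$. Put $\omega_i = i+\delta/2+1/(p-1)$, and let $\Lambda_i$ be the lattice with coordinates $\phi_i,\ldots,\phi_r$ and form
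$$\phi_i^2/\omega_i+\sum_{l>i}(\phi_l-\phi_{l-1})^2.$$
We set $\Lambda_{r+1}=0$. By Lemma \ref{Lform}, the antisymmetric part is $\Lambda_0$ scaled by $2\kappa$. With $j = \delta+2i$, we have $2\omega_i \equiv j-2 \pmod p$ and $\kappa p^{2i} = p^{j-1}(p+1)\psi/12$.

If $i=r$, then $\Lambda_i$ has type $(p^{2i}/\omega_i)$. If $i<r$ and $p \nmid j$, then $\omega_{i+1}$ is a unit, and the identity
$$\frac{\phi_i^2}{\omega_i}+(\phi_{i+1}-\phi_i)^2 = \frac{\omega_{i+1}}{\omega_i}\Big(\phi_i-\frac{\omega_i}{\omega_{i+1}}\phi_{i+1}\Big)^2+\frac{\phi_{i+1}^2}{\omega_{i+1}}$$
splits $\Lambda_i$ into a summand of type $(p^{2i}/\omega_i)$ and $\Lambda_{i+1}$. If $i<r$ and $p \mid j$, then $p$ divides $\omega_{i+1}$, while $\omega_i$ and $\omega_{i+2}$ are units. The Gram matrix of $\Lambda_i$ is now divisible by $p^{2i+1}$, and that of the first two basis vectors is
$$p^{2i+1}\begin{pmatrix}\omega_{i+1}/(p\,\omega_i) & -1\\ -1 & up\end{pmatrix}, \qquad u \in \{1,2\}.$$
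So $\Lambda_i$ splits into a summand of type $(p^{2i+1},p^{2i+1})$ and $\Lambda_{i+2}$. When we iterate this starting from $\Lambda_0$, the number $\omega_i$ is a unit at every step, except that $\omega_0 = p/(p-1)$ if $n$ is even. After scaling by $2\kappa$, we obtain, up to units, the $a_j$ with $n-j$ even.

\emph{The case $\rho = p = 2$.} Subtract a multiple of $F$ to make $\phi_r^-=0$. For an odd integer $\omega>0$ and $i' \in \{i,i+1\}$ with $i' \leq r$, let $\Lambda(i,i',\omega)$ be the lattice with coordinates $\phi_l^- \in 2^l\ZZ_2$ for $i \leq l<r$ and $\phi_l^+ \in 2^l\ZZ_2$ for $i' \leq l \leq r$, and with form
$$(\phi_{i'}^+-\phi_i^-)^2/\omega+\sum_{l>i}(y_l^-)^2+\sum_{l>i'}(y_l^+)^2.$$
We set $\Lambda(r,r+1,\omega)=0$, and note that $\Lambda(r,r,\omega)$ has type $(4^r)$. If $i<r$, the Gram matrix of $\Lambda(i,i',\omega)$ is divisible by $2^{i+i'}$, and the basis vectors for $\phi_i^-$ and $\phi_{i'}^+$ have Gram matrix
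$$\frac1\omega\begin{pmatrix}4^i(\omega+1) & -2^{i+i'}\\ -2^{i+i'} & 4^{i'}u\end{pmatrix}, \qquad u \in \{1,\omega+1\}.$$
Its determinant is $4^{i+i'}$ times a unit. So these vectors span a summand of type $(2^{i+i'},2^{i+i'})$, with complement $\Lambda(i+1,i'+1,\omega+2)$.

If $n$ is odd, then $\kappa=3\nu$, and $L_0\otimes\ZZ_2$ is $\Lambda(0,0,3)$ scaled by $\kappa$. If $n$ is even, then $\kappa=6\nu$ and the Gram matrix is divisible by $\nu$. The basis vectors for $x_0$ and $\phi_0^+$ have Gram matrix $\nu\left(\begin{smallmatrix}2&-1\\-1&u\end{smallmatrix}\right)$ with $u \in \{2,8\}$. They span a summand of type $(\nu,\nu)$, whose complement is $\Lambda(0,1,5)$ scaled by $\kappa$. In both cases, iterating the splitting gives the type $(a_1,\ldots,a_n)$.
\end{proof}

\begin{lem}\label{Lsplit}
Let $p \leq 3$. Then $L_0\otimes\ZZ_p = U \perp U'$, where $U$ has type $(a_1,a_2)$ and $U'$ has type $(a_3,\ldots,a_n)$. The sublattice defined by $x^++x_0 \equiv x^-+x_0 \equiv 0 \pmod p$ is $pU \perp U'$.
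\end{lem}

\begin{proof}
The numbers $a_1/\nu$ and $a_2/\nu$ are $p$-adic units, and $a_j/\nu \in p\ZZ_p$ for $j \geq 3$. By Proposition \ref{PL0}, the form divided by $\nu$ is integral, and its reduction modulo $p$ has rank two. Let $U$ be spanned by lifts of a basis of a complement to the radical. This gives the decomposition, and $pU \perp U'$ is the preimage of the radical. By Lemma \ref{Lintersection}, we have $V\cdot C_{\pm n}/\nu \equiv x^\mp+x_0 \pmod p$. So $pU \perp U'$ is contained in the sublattice in the statement, and both have index $p^2$.
\end{proof}

\begin{prop}\label{PL1}
Assume that $M>1$ or $p \geq 5$. For every prime $\rho$, the lattice $L_1\otimes\ZZ_\rho$ has type $(b_1,\ldots,b_n)$. In particular, the $b_j$ are integers, and $\disc L_1 \cong \bigoplus_j \ZZ/b_j$.
\end{prop}

\begin{proof}
By Lemma \ref{Lclasses} and Proposition \ref{PL0}, we may assume that $\rho = h \in \{2,3\}$ and $s_h>0$. We have to show that imposing the congruences \eqref{Econgruences} multiplies $a_j$ by $h^2$ exactly for $j \in I_h$. In the ramified case, this is Lemma \ref{Lsplit}. In the other two cases we use the diagonal coordinates from the first part of the proof of Proposition \ref{PL0}.

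In the inert case, $p \equiv (p-1)/2 \equiv -1 \pmod h$. So the congruence says that $h$ divides $\alpha$ if $n$ is odd, and that $h$ divides $\beta$ if $n$ is even. This is the coordinate with index $1$. In the split case, $(p-1)/2 \equiv 0 \pmod h$. Hence $\beta \equiv x_0$ and $y_i^\pm \equiv -x_{\pm(\delta+2i-2)}$, and the congruences say that $h$ divides every coordinate other than $\alpha$. The last assertion follows because the form on $L_1 \subset L$ is integral.
\end{proof}

\end{document}
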